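# Volumes of divisors and epsilon multiplicities that are not periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Küronya, Lozovanu and Maclean asked whether the volume of a Cartier divisor is always a period. We show that it is not. There is a line bundle on a smooth rational projective variety whose volume is transcendental over the field generated by all periods. The same holds for the epsilon multiplicity of an integrally closed ideal in a polynomial ring, and for that of a homogeneous prime ideal in a normal graded domain. These results follow from a universality theorem: every real number whose digits can be computed quickly is a rational linear combination of volumes, and also of epsilon multiplicities.

## 1. Introduction

We work over $\overline{\mathbb Q}$. All the invariants considered are unchanged by extension to $\mathbb C$. The volume of a divisor $D$ on a $d$-dimensional projective variety, and the epsilon multiplicity of a homogeneous ideal $I$ in a $d$-dimensional standard graded domain $(R,\mathfrak m)$, are
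$$\operatorname{vol}(D)=\limsup_n \frac{h^0(nD)}{n^d/d!},\qquad \varepsilon(I)=\limsup_n\frac{\operatorname{length}H^0_{\mathfrak m}(R/I^n)}{n^d/d!}.$$

**Previous results.** Irrational volumes go back to Cutkosky [Cu]. Küronya, Lozovanu and Maclean [KLM] proved that the set of volumes is countable and contains transcendental numbers. Bornträger and Nickel [BN] realized $\pi$ and many algebraic numbers as volumes. Cutkosky, Hà, Srinivasan and Theodorescu [CHST] found an irrational epsilon multiplicity. Das, Landsittel and Pham [DLP] recently found a transcendental one, in a singular five-dimensional ring.

The values in all these examples are periods in the sense of Kontsevich and Zagier [KZ]. This suggests the following question from [KLM, §3].

> *Is the volume of an integral Cartier divisor on an irreducible projective variety always a period?*

Similarly, [DLP, §7] asks for the arithmetic range of $\varepsilon$. It also asks whether transcendental values occur in regular rings, for homogeneous prime ideals, or for integrally closed ideals.

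**New results.** Let $\mathcal K\subset\mathbb C$ be the field generated by all periods.

**Theorem A.** *Each of the following sets contains a number that is transcendental over $\mathcal K$:*

*(a) the volumes of big line bundles on smooth rational projective varieties;*

*(b) the numbers $\varepsilon(I)$, where $I$ is an integrally closed ideal in a polynomial ring, generated by forms of one degree;*

*(c) the numbers $\varepsilon(P)$, where $P$ is a homogeneous prime ideal in a normal standard graded domain.*

Thus the question of [KLM] has a negative answer, and transcendence occurs in each of the three classes named in [DLP]. No conjecture about periods is assumed. The main ingredient is the following theorem.

**Theorem B.** *Let $b\ge2$ be an integer. Let $f(n)$ be the number of accepting paths of a nondeterministic one-tape Turing machine that, given $n$ in binary, halts within $O(n^{1/3})$ steps on every path. Then*
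$$\sum_{n\ge1} f(n)\,b^{-n}$$
*lies in the $\mathbb Q$-span of each of the sets (a), (b), (c).*

For example, Liouville's number $\sum_k10^{-k!}$ and the number $\sum_{p\text{ prime}}2^{-p}$ are rational linear combinations of volumes.

Our examples have very large dimension. In each of the three classes the proof produces a finite list containing a number as in Theorem A, without deciding which member it is.

**Method and credit.** Sections 2–5 prove Theorem B. We integrate products of three kinds of volume function. One detects integers, one tests $y=x^2$, and one evaluates linear representations of a free group. Together they count computations. Section 6 gives a digit extraction formula for the integrals that generate $\mathcal K$. Section 7 diagonalizes against all such formulas.

We use Cutkosky's projective bundles, and the involutions of Wehler varieties studied by Cantat and Oguiso [CO]. Reading a group action on an invariant subvariety is inspired by Lesieutre [Le]. Coding computations by bit masks follows Jones and Matiyasevich [JM]. Yoshinaga [Yo] first constructed a non-period by diagonalization. Grabowski's encoding of Turing machines in $\ell^2$-Betti numbers [Gr] is a precedent in spirit.

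**Conventions.** We write $x_+=\max(x,0)$. We freely use the basic properties of volume [La, §2.2]: continuity on $N^1(X)_{\mathbb R}$, homogeneity, and its behavior under birational and finite maps. The volume of an exterior product is a binomial coefficient times the product of the volumes.

Let $\pi:\mathbb P(L_0\oplus\dots\oplus L_r)\to X$ have tautological class $\xi$, and let $d=\dim X$. For $s>0$,
$$\operatorname{vol}(s\xi+\pi^*D)=\frac{(d+r)!}{d!}\int_{\mu_i\ge0,\ \sum\mu_i=s}\operatorname{vol}\Big(D+\sum\mu_iL_i\Big)\,d\mu_1\cdots d\mu_r. \tag{1}$$
See [BN] or [DLP, Lemma 5.1].

## 2. A space of volume integrals

Let $\mathcal W$ be the $\mathbb Q$-span of the numbers
$$J(Y;A,M)=\int_0^\infty\operatorname{vol}_Y(A-sM)\,ds,$$
where $Y$ is a normal rational projective variety of positive dimension and $A,M$ are ample $\mathbb Q$-divisors. Rescaling $A$ or $M$ multiplies $J$ by a positive rational number. Taking $Y=\mathbb P^1$ shows that $\mathbb Q\subset\mathcal W$.

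The next lemma is a version of formulas in [CHST, DLP].

**Lemma 2.1.** *Let $R$ be a normal standard graded domain of dimension $d+1\ge2$, and let $I\ne0$ be generated in degree $c$. Let $W\to\operatorname{Proj}R$ be projective and birational, with $I\mathcal O_W=\mathcal O(-E)$ invertible. Let $H$ be the pullback of $\mathcal O(1)$. Then*
$$\varepsilon(I)=(d+1)\int_0^c\operatorname{vol}_W(tH-E)\,dt .$$
*If $I'$ is generated in degree $c'$ and $I'\mathcal O_W=I\mathcal O_W$, then $\varepsilon(I')-\varepsilon(I)\in\mathbb Q$.*

*Proof.* We may take $W$ to be the blow-up of $I$. For large $n$, the saturation of $I^n$ is $\bigoplus_m H^0(mH-nE)$. The Rees algebra is standard bigraded. Hence, by Serre's theorem, there is $a$ with $(I^n)_m=H^0(mH-nE)$ whenever $n\ge a$ and $m\ge cn+a$. Also $(I^n)_m=0$ for $m<cn$. The length defining $\varepsilon$ is therefore
$$\sum_{0\le m<cn}h^0(mH-nE)+O(n^d).$$
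By [BGJKM, Proposition 3.5.1], each summand equals $\operatorname{vol}(mH-nE)/d!+o(n^d)$, uniformly in $m$. Riemann sums give the formula. The last claim holds because $tH-E$ is nef for $t\ge\min(c,c')$. ∎

**Proposition 2.2.** *$\mathcal W$ is contained in the $\mathbb Q$-span of each of the sets (a), (b), (c).*

*Proof.* Each set contains $1$. So it suffices to treat $J=J(Y;A,M)$ with $d=\dim Y\ge2$. We may assume that $A$ and $M$ are very ample, and we may replace $M$ by multiples.

(a) Arrange that $A-M$ is not big. By (1), the tautological bundle on $\mathbb P(A\oplus(A-M))$ has volume $(d+1)J>0$. Pull it back to a resolution.

(b) Choose sections $s_0,\dots,s_d$ of $M$ defining a birational map to $\mathbb P^d$, and a general section $s_{d+1}$. On $Y'=Y\times\mathbb P^1$ consider the sections
$$u_0s_0,\ \dots,\ u_0s_d,\ u_1s_{d+1}$$
of $M'=M\boxtimes\mathcal O(1)$. They have no fixed component and define a birational map to $\mathbb P^{d+1}$. Resolve it by $p:W\to Y'$ and $q:W\to\mathbb P^{d+1}$, with $W$ smooth. Then $H=q^*\mathcal O(1)=p^*M'-Z$, where $Z$ is effective and $p$-exceptional.

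For $e\ge1$ put $A'=A\boxtimes\mathcal O(e)$. The free linear system $|p^*A'|$ pushes forward under $q$ to a system of forms of some degree $c$. These generate an ideal $I_e$ with $I_e\mathcal O_W=\mathcal O(-E)$ and $cH-E\sim p^*A'$. For $s\ge0$ the class
$$(c-s)H-E=p^*(A'-sM')+sZ$$
has the same volume as $A'-sM'$, and this volume is zero for $s>c$. Lemma 2.1 gives
$$\varepsilon(I_e)=(d+2)(d+1)\int_0^\infty(e-s)_+\operatorname{vol}_Y(A-sM)\,ds .$$
Thus $\varepsilon(I_{e+1})-\varepsilon(I_e)=(d+2)(d+1)J$ for large $e$.

For large $c'$, the ideal $\overline{I_e}\cap\mathfrak m^{c'}$ is integrally closed and generated in degree $c'$. By Lemma 2.1, its epsilon multiplicity differs from that of $I_e$ by a rational number.

(c) Arrange that the section ring of $M$, which is normal, is standard graded. For large $c$, choose a prime divisor $D\in|cM-A|$, and let $P$ be its homogeneous prime ideal. For large $c'$, Lemma 2.1 gives $\varepsilon(P_{\ge c'})\in(d+1)J+\mathbb Q$. Since $P/P_{\ge c'}$ has finite length, the length of $P^n/(P_{\ge c'})^n$ is eventually a polynomial in $n$, by Amao's theorem [Am]. Hence $\varepsilon(P)-\varepsilon(P_{\ge c'})\in\mathbb Q$. ∎

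A *probe* on $\mathbb R^k$ is a function $t\mapsto\operatorname{vol}_X(D(t))$, where $X$ is a normal rational projective variety and $D:\mathbb R^k\to N^1(X)_{\mathbb R}$ is a rational affine map.

A function is *admissible* if it is a polynomial over $\mathbb Q$ in

- functions $\ell_+$, with $\ell$ rational affine, and
- probes whose classes $D(t_*)$ are all ample at one common point $t_*$.

Since $\ell=\ell_+-(-\ell)_+$, ordinary polynomials are admissible. We define the degree of an admissible expression by giving $\ell_+$ weight $1$ and a probe weight $\dim X$.

**Lemma 2.3.** *Let $g$ be admissible on $\mathbb R^k$ and supported in $\{t_1\ge1,\ |t_i|\le Ct_1\text{ for all }i\}$. For every integer $E\ge\deg g+k+2$, the integral $\int g(t)\,t_1^{-E}dt$ converges absolutely and lies in $\mathcal W$.*

*Proof.* Put $G(u,x)=u^{E-k-1}g(x/u)(1-x_1)_+$ for $u>0$, and $G=0$ for $u\le0$. Then $G$ has compact support. By homogeneity it is a polynomial in functions $\ell_+$ and in probes whose maps $D$ are linear and ample at $e=(1,t_*)$. In particular $G$ is continuous. Substituting $x=ut$ gives absolute convergence and
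$$\int G=\frac1{E(E+1)}\int g(t)\,t_1^{-E}dt.$$

Perturb $e$ so that none of the nonconstant $\ell$ occurring in $G$ is constant along $e$. Choose a rational basis $e_0,\dots,e_k$ of vectors close to $e$. Then all $D(e_i)$ are ample, and each nonconstant $\ell$ either increases along every $e_i$ or decreases along every $e_i$.

Let $w_i$ be the coordinates for this basis, and let $\Pi$ be a rational box in these coordinates containing the support of $G$. If $\ell$ decreases, write
$$\ell_+=(-\ell)_++C'-(C'-\ell)_+$$
on $\Pi$, with $C'$ large. If $\ell$ increases, regard $\ell_+$ as a volume on $\mathbb P^1$. Taking products of varieties, we see that $G|_\Pi$ is a rational linear combination of $1$ and of probes $\operatorname{vol}_X(D(w))$ for which every $M_i=D(e_i)-D(0)$ is ample. After rescaling the basis, the $M_i$ are integral.

For large $K$, the indicator function of $\Pi$ is almost everywhere a signed sum of the indicators of the simplices $\{w_i\ge z_i,\ \sum w_i\le K\}$, where $z$ runs over the vertices of $\Pi$. By (1), the integral of $\operatorname{vol}_X(D(w))$ over such a simplex is a rational multiple of
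$$J\Big(\mathbb P\big(\textstyle\bigoplus M_i\big);\ (K-\sum z_i)\xi+\pi^*D(z),\ \xi\Big).$$
Both classes here are ample when $K$ is large. ∎

## 3. Three kinds of probe

Put $\operatorname{Det}(a,b,c)=ac-b^2$ if $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$ is positive definite, and $0$ otherwise. In particular, $(y-x^2)_+=\operatorname{Det}(1,x,y)$.

**Lemma 3.1.** *$\operatorname{Det}$ is a rational multiple of a probe whose class is ample at every positive definite matrix.*

*Proof.* Let $C$ be the elliptic curve $y^2=x^3+1$. On $C\times C$, the span of the two fibers and the diagonal is rationally identified with the space of symmetric $2\times2$ matrices. The ample classes are the positive definite ones, and the volume is $2\operatorname{Det}$; see [La, §1.5.B].

These classes are invariant under the diagonal action of $\mu_6$, so they descend to the quotient. The function field of the quotient is generated by $s=x_2/x_1$, $t=y_2/y_1$ and $w=x_1^3$. The relation $t^2(w+1)=s^3w+1$ is linear in $w$, so the quotient is rational. ∎

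**Lemma 3.2.** *There is a probe $\operatorname{vol}D(\tau,y)$, coming from a surface, with the following properties. Put $z=\tau^2-y$. Then $D$ is ample for $z<0$, and for $z\le\frac14$,*
$$\operatorname{vol}D-D^2=\sum_{m\in\mathbb Z}\big(z-(\tau-m)^2\big)_+^2 .$$

*Proof.* Blow up the nine base points of a general pencil of plane cubics. Let $F=-K$ be the fiber class, and let $C_0$ be an exceptional curve. Let $\Lambda=\langle C_0,F\rangle^\perp$, with the positive definite form $|v|^2=-v^2$.

All fibers are irreducible, so by adjunction every negative curve is a $(-1)$-curve. The classes $C$ with $C^2=-1$ and $C\cdot F=1$ are
$$C_v=C_0+v+\tfrac12|v|^2F\qquad(v\in\Lambda).$$
Each is effective by Riemann–Roch, hence is a section plus fibers. Since $C_v^2=-1$, it is a section.

Choose $r\in\Lambda$ with $|r|^2=2$, and set $D=C_0+\tau r+(y+1)F$. Then
$$D\cdot F=1,\qquad D^2=1-2z,\qquad D\cdot C_v=\tfrac12|v-\tau r|^2-z .$$
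So $D$ is big for $z\le\frac14$ and ample for $z<0$.

The negative part of the Zariski decomposition has negative definite support, so it consists of disjoint $(-1)$-curves. Hence $\operatorname{vol}D=D^2+\sum_v(-D\cdot C_v)_+^2$. If $v\notin\mathbb Zr$, then
$$|v-\tau r|^2\ge|v|^2-\tfrac12(v\cdot r)^2\ge\tfrac12.$$
So only the vectors $v=mr$ contribute. ∎

For the third probe we need some notation. Given a quadratic form with nonzero diagonal coefficients, let $r_i$ be the nontrivial linear involution that preserves the form and changes only the coordinate $x_i$.

The congruence subgroup $\Gamma(2)\subset SL_2(\mathbb Z)$ is the product of $\{\pm1\}$ and the free group on
$$\mathsf A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad \mathsf B=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Let $\Delta=\langle s_1,s_2,s_3\mid s_i^2=1\rangle$. Define $\gamma:\Gamma(2)\to\Delta$ by $-1\mapsto1$, $\mathsf A\mapsto s_3s_2$ and $\mathsf B\mapsto s_1s_2$. Its kernel is $\{\pm1\}$.

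A rational ternary form $Q_0$ with nonzero diagonal coefficients makes $\Delta$ act on $\mathbb Q^3$, through $s_i\mapsto r_i$. A *coefficient* is a function on $\Gamma(2)$ of the form
$$\psi(M)=\varphi(\gamma(M)v),$$
for some such $Q_0$, some $v\in\mathbb Q^3$, and some rational linear form $\varphi$.

**Lemma 3.3.** *For each coefficient $\psi$ there are an admissible function $O$ on $\mathbb R^9$, a polynomial map $P$ over $\mathbb Q$, and a polynomial $h$ over $\mathbb Z$, with the following property. For $M\in\Gamma(2)$ and integers $j\ge1$ and $k$, we have $P(M,j,k)\in\mathbb Z^9$ and $h(M,j,k)\geq 1$. Moreover, if $\|t-P(M,j,k)\|_\infty<1/h(M,j,k)$, then*
$$O(t)=\begin{cases}1&\text{if }j\psi(M)=k,\\0&\text{otherwise.}\end{cases}$$

*Proof.* **Step 1: linear algebra.** In seven variables, put
$$Q=Q_0+(x_4-x_5)^2+(x_6-x_7)^2-x_4(\varphi-x_6)-x_5x_6 ,$$
where $Q_0$ and $\varphi$ depend on $x_1,x_2,x_3$. Start with the vector $\hat v=(v,0,0,0,\frac12)$. Applying $\gamma(M)$ and then $(r_7r_6)^k$ gives $(\gamma(M)v,0,0,k,k+\frac12)$.

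From this point on, $r_4$ acts by $x_4\mapsto2x_5-x_4+\alpha$ and $r_5$ by $x_5\mapsto2x_4-x_5+k$, where $\alpha=\psi(M)-k$. By induction, applying $(r_5r_4)^j$ gives
$$x_4=j^2\alpha+j(j-1)k=j\big(j\psi(M)-k\big),\qquad x_5=j(j+1)\alpha+j^2k. \tag{2}$$

**Step 2: the variety.** Let $F_0$ be the sum of $Q$ and a general combination of the monomials having total degree at least $3$ and degree at most $2$ in each variable. By Bertini's theorem, $\{F_0=0\}\subset(\mathbb P^1)^7$ is smooth away from the origin. It is therefore integral. Let $F_1$ be general of multidegree $(2,\dots,2)$, and put
$$X=\{F_0+uF_1=0\}\subset(\mathbb P^1)^7\times\mathbb P^1 .$$
This is the blow-up of $(\mathbb P^1)^7$ along the smooth locus $F_0=F_1=0$. So $X$ is smooth and rational, and the $x_i$ are local coordinates at the origin $o$.

Forgetting $x_i$ defines a map of degree two from $X$ to $(\mathbb P^1)^6\times\mathbb P^1$. Its fibers have positive dimension only where the three coefficients of the quadratic in $x_i$ vanish. This locus has codimension at least $3$. For $u\ne0$ that follows from the generality of $F_1$, and for $u=0$ from the irreducibility of $F_0$. Hence the covering involution $\sigma_i$ is an isomorphism in codimension one.

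Vieta's formula shows that $\sigma_i$ is regular at $o$, fixes $o$, and has derivative $r_i$ there. Let $Y$ be the blow-up of $X$ at $o$, with exceptional divisor $Z$. The $\sigma_i$ lift to $Y$, and the lifts are local isomorphisms along $Z$.

Let $\Delta$ act through $s_i\mapsto\sigma_i$, and put $g=(\sigma_5\sigma_4)^j(\sigma_7\sigma_6)^k\gamma(M)$. Let $p=[\hat v]\in Z$. Let $G$ be the strict transform of $\{x_4=0\}$, which is a prime divisor. By (2),
$$g(p)\in G\iff j\psi(M)=k. \tag{3}$$

**Step 3: the action on divisor classes.** A basis of $\operatorname{Pic}Y$ consists of $Z$, the fiber class $h_0$ of $u$, and the fiber classes $h_1,\dots,h_7$ of the $x_i$. Let $c_i(D)$ be the coefficient of $h_i$ in $D$. Pushing $h_i$ down the $i$-th double cover and pulling it back gives
$$\sigma_i^*D=D+c_i(D)\alpha_i,\qquad \alpha_i=h_0+2(h_1+\dots+h_7)-4h_i .$$
The product $\sigma_5^*\sigma_4^*$ is unipotent on $\langle\alpha_4,\alpha_5\rangle$ and trivial on the quotient. So its powers are polynomial in the exponent. The same holds for $\sigma_7^*\sigma_6^*$.

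The matrix $(c_a(\alpha_b))_{1\le a,b\le3}$ is invertible. Hence, as a representation of $\Delta$, the space $N^1(Y)_{\mathbb Q}$ is the direct sum of the fixed subspace $\{c_1=c_2=c_3=0\}$ and the quotient by that subspace. In the quotient, identify $h_1,h_2,h_3$ with the matrices $ww^{t}$ for the column vectors $w=(1,0),(1,1),(0,1)$. Then $\sigma_i$ acts by $S\mapsto R_iSR_i^{t}$, where
$$R_1=\begin{pmatrix}1&0\\2&-1\end{pmatrix},\quad R_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad R_3=\begin{pmatrix}1&-2\\0&-1\end{pmatrix}.$$
Since $R_3R_2=\mathsf A$ and $R_1R_2=\mathsf B$, the pushforward by $\gamma(M)$ acts by $S\mapsto MSM^t$. Thus the entries of $g_*$ and of $g^*=g_*^{-1}$ are polynomials in $(M,j,k)$.

**Step 4: testing whether a point lies on $G$.** Let $H$ be very ample on $Y$. Since $G\sim h_4-Z$ and $h_4|_G$ is trivial,
$$\mu:=-G^2H^5=GZH^5>0.$$
Put $L=2H+aG$, with $a$ a large integer. For every $L'$ in some neighborhood $U$ of $L$, the class $L'-H-aG$ is ample and $L'GH^5<-\mu$. We claim that for $L'\in U$ and every point $q\in Y$,
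$$\operatorname{vol}_Y(L')-\operatorname{vol}_{\mathrm{Bl}_qY}(L'-E_q)=\begin{cases}0&\text{if }q\in G,\\1&\text{if }q\notin G.\end{cases} \tag{4}$$

By continuity we may assume that $L'$ is rational. Take $m$ sufficiently divisible.

Write any member of $|mL'|$ as $cG+D'$, where $D'$ does not contain $G$. Then $0\le D'GH^5<(c-m)\mu$, so $c>m$. If $q\in G$, every section of $mL'$ therefore vanishes to order at least $m$ at $q$. This proves the first case.

If $q\notin G$, then $m(L'-H)$ has a section that does not vanish at $q$. Also $H^0(mH)$ surjects onto $\mathcal O_q/\mathfrak m_q^m$. Hence so does $H^0(mL')$. The length of $\mathcal O_q/\mathfrak m_q^m$ is asymptotic to $m^7/7!$, which proves the second case.

Finally, for $t\in N^1(Y)_{\mathbb R}=\mathbb R^9$ put
$$O(t)=1-\operatorname{vol}_Y(t)+\operatorname{vol}_{\mathrm{Bl}_pY}(t-E_p).$$
Both classes are ample at $t=2H$, so $O$ is admissible. Put $P=g^*L$. By Step 3 there is a polynomial $h\ge1$ such that $\|t-P\|_\infty<1/h$ implies $g_*t\in U$. The map $g$ induces an isomorphism in codimension one from $\mathrm{Bl}_pY$ to $\mathrm{Bl}_{g(p)}Y$. The lemma now follows from (3) and (4), applied with $L'=g_*t$ and $q=g(p)$. ∎

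## 4. Counting with volumes

A *system* is a finite list of conditions on integer unknowns. Each condition is a polynomial equation over $\mathbb Z$, a polynomial inequality over $\mathbb Z$, or a *coefficient condition*
$$M\in\Gamma(2),\qquad j\ge1,\qquad j\psi(M)=k.$$
Here $\psi$ is a fixed coefficient, and $j$, $k$ and the entries of $M$ are unknowns.

**Proposition 4.1.** *Let $\mathcal S$ be the solution set of a system in unknowns $m_1,m_2,m_3,\dots$. Suppose that $m_1\ge1$ and all $|m_i|\le m_1$ on $\mathcal S$. Then there is an integer $e\ge1$ such that, for all integers $a_2,a_3$,*
$$\sum_{m\in\mathcal S,\ m_2=a_2,\ m_3=a_3}m_1^{-e}\ \in\ \mathcal W .$$

*Proof.* **Step 1: normal form.** Add the equations $m_2=a_2$ and $m_3=a_3$. Adding unknowns that are polynomial functions of the old ones does not change the sum. In this way, using $2xy=(x+y)^2-x^2-y^2$, we reduce to conditions of three types:

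1. linear inequalities $\ell(m)\ge0$ with integer coefficients;
2. equations $m_j=m_i^2$;
3. coefficient conditions.

For each condition of type 3, we include among the unknowns the value of $h$ and the nine coordinates of $P$ from Lemma 3.3. We arrange that these values, and the requirements $M\in\Gamma(2)$ and $j\ge1$, are forced by conditions of types 1 and 2. By making copies of unknowns, we arrange that the pairs in type 2 and the 9-tuples in type 3 are pairwise disjoint.

All unknowns are polynomially bounded in $m_1$. Fix $\nu\in\{1,2\}$. Adjoin in the same way an unknown $N=\nu Cm_1^c$ and eight copies $N_1,\dots,N_8$ of it. Choose $C$ and $c$, independently of $a_2,a_3,\nu$, so that $N\ge3$ and every unknown has absolute value at most $N$. Include these inequalities in the system.

Let $K$ be the final number of unknowns.

**Step 2: the integrand.** Attach real variables $\tau_i,y_i$ to each unknown $m_i$. We write $\tau_N,\tau_{N_i}$ for the variables attached to $N,N_i$. Take three further real variables $x,\eta,T$.

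The function $\theta(s)=3(s+\frac23)_+-3(s+\frac13)_+$ equals $0$ for $s\le-\frac23$ and $1$ for $s\ge-\frac13$. Let $\Theta(\tau)$ be the product, over all conditions, of the following tests:

- $\theta(\ell(\tau))$ for type 1;
- $\theta(\tau_j-\tau_i^2)-\theta(\tau_j-\tau_i^2-1)$ for type 2;
- the function $O$, evaluated on the relevant 9-tuple, for type 3.

With $D$ as in Lemma 3.2, put
$$\kappa(\tau,y,\eta)=(y-\tau^2+\eta)_+\big(\operatorname{vol}D(\tau,y)-D(\tau,y)^2\big).$$
For $\eta\le\frac14$, this function is nonnegative, it vanishes unless $0<\tau^2-y<\eta$, and
$$\int\kappa\,dy=\frac1{12}\sum_{m\in\mathbb Z}\big(\eta-(\tau-m)^2\big)_+^4 . \tag{5}$$
For $\eta>0$, this is a sum of symmetric bumps centered at the integers. Each bump has radius $\sqrt\eta$ and mass $\frac{64}{945}\eta^{9/2}$.

The next factor will produce an exact function of $N$, although $\tau_N$ only approximates $N$. Put
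$$p(T)=12\int\kappa(T-\tfrac12,y_0,\tfrac14)\,dy_0=\{T\}^4(1-\{T\})^4,$$
where $\{T\}$ is the fractional part. For a polynomial $R(s)=\sum_{j\le8}c_js^j$, put
$$\widehat R=\sum_jc_j\prod_{i=1}^{j}(T-\tau_{N_i}).$$
Let $R_1=s^4(1+s)^4$, $R_2=s^5+s^7$ and $s_0=T-\tau_N$. Define
$$\Omega=\big(\theta(s_0)-\theta(s_0-1)\big)\frac{\widehat R_1-p(T)}8+\theta(s_0-1)\widehat R_2 .$$
For a small rational $\delta>0$, our integrand is
$$g=\Omega\cdot(x-T^2)_+\cdot(\delta^2-\eta x)_+\cdot\Theta(\tau)\cdot\prod_{i=1}^K\kappa(\tau_i,y_i,\eta).$$

**Step 3: the integral lies in $\mathcal W$.** Split off the term of $g$ containing $p(T)$, and restore the variable $y_0$ in that term. We check that Lemma 2.3 applies to both resulting integrands, with $x$ in the role of $t_1$.

Only $x>0$ matters, and there $(\delta^2-\eta x)_+=\operatorname{Det}(\eta,\delta,x)+\delta^2-\eta x$. So both integrands are polynomials in probes and functions $\ell_+$.

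To find a common ample point, take $(\tau_i,\tau_j)=(0,1)$ on each pair of type 2, and the ample point of $O$ on each 9-tuple. These choices are compatible by the disjointness in Step 1. Then take $T=0$, $x=\eta=1$, and all $y_i$ large.

On the support of either integrand, the linear tests give $\tau_N>\frac73$ and $|\tau_i|<\tau_N+\frac23$. The other factors then give
$$T>\tau_N-\tfrac23,\qquad T>1,\qquad x>T^2,\qquad0<\eta<\delta^2/x . \tag{6}$$
It follows that $x>1$ and that every variable, including each $y_i$, is $O(x)$.

Thus $\int g\,x^{-E}\in\mathcal W$ for some integer $E$ that does not depend on $a_2$, $a_3$, $\nu$ or $\delta$.

**Step 4: evaluation.** Work in the region (6). By (5), we need only consider points with $\|\tau-m\|_\infty<\sqrt\eta<\delta/T$ for some $m\in\mathbb Z^K$. We claim that, for small $\delta$, the value $\Theta(\tau)$ is $1$ if $m$ is a solution and $0$ otherwise.

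First, $\ell(\tau)$ is within $\frac13$ of the integer $\ell(m)$, so the tests of type 1 are exact. Suppose they are all passed. Then $|m_i|\le N$ and $T>N-1$, so $\|\tau-m\|_\infty<2\delta/N$. Therefore $\tau_j-\tau_i^2$ is within $\frac13$ of $m_j-m_i^2$, and the tests of type 2 are exact. If these are passed too, then the tests of type 3 are exact by Lemma 3.3, because $h\le N$. This proves the claim.

Fix a solution $m$. Put $s=T-N$ and $w(s)=s_+^5+s_+^7$. The bumps in (5) are symmetric, so averaging over the variables $\tau_{N_i}$ replaces $\widehat R$ by $R(s)$. Since $|s-s_0|<\frac13$, we have the following.

- Where $\theta(s_0)-\theta(s_0-1)\ne0$, we have $|s|<1$, and so $(R_1(s)-p(T))/8=w(s)$.
- Where $\theta(s_0-1)\ne0$, we have $s>0$, and so $R_2(s)=w(s)$.
- Where $w(s)\ne0$, we have $\theta(s_0)=1$.

Thus $\Omega$ may be replaced by $w(T-N)$.

Integrating over all $\tau_i,y_i$ now gives a rational multiple of $\eta^{9K/2}$. Next integrate over $\eta$, and then over $x$. Put $E'=2E+9K-2$. Up to a positive rational factor independent of $m$, the contribution of $m$ is
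$$\int_N^\infty w(T-N)\,T^{-E'}dT=B(6,E'-6)\,N^{6-E'}+B(8,E'-8)\,N^{8-E'},$$
where the beta values are positive rational numbers.

Sum over the solutions and substitute $N=\nu Cm_1^c$. The choices $\nu=1$ and $\nu=2$ give two independent rational combinations of
$$\sum m_1^{-c(E'-6)}\qquad\text{and}\qquad\sum m_1^{-c(E'-8)},$$
and both combinations lie in $\mathcal W$. So $e=c(E'-6)$ has the required property. ∎

## 5. Proof of Theorem B

We first define some relations by systems whose auxiliary unknowns are uniquely determined. Let $\chi:\Gamma(2)\to\mathbb Z$ be the homomorphism with $\chi(\mathsf A)=\chi(\mathsf B)=1$.

**Powers and digits.** Fix an integer $\lambda\ge2$, and take
$$Q_0=(x_1+x_2+x_3)(x_1+\lambda x_2+x_3),\qquad v=(0,1,-1).$$
Each $r_i$ exchanges the two planes of $\{Q_0=0\}$. On the first plane,
$$\gamma(\mathsf A):(x_1,x_2)\mapsto(x_1,\ x_2/\lambda),\qquad \gamma(\mathsf B):(x_1,x_2)\mapsto\big(x_1+(1-\tfrac1\lambda)x_2,\ x_2/\lambda\big).$$
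So the ratio $\zeta=x_1/((\lambda-1)x_2)$ transforms by $\zeta\mapsto\lambda\zeta$ and $\zeta\mapsto\lambda\zeta+1$, respectively.

Let $\zeta_\lambda(M)$ be the value of $\zeta$ at $\gamma(M)v$. Then $\lambda^{-\chi(M)}$ and $\lambda^{-\chi(M)}\zeta_\lambda(M)$ are coefficients. Suppose $M=C_0\cdots C_{l-1}$ is a word in $\mathsf A$ and $\mathsf B$ without inverses. Then
$$\zeta_\lambda(M)=\sum_{i:\ C_i=\mathsf B}\lambda^i. \tag{7}$$

For $n\ge0$, the relation $x=\lambda^n$ is the coefficient condition $x\lambda^{-\chi(M)}=1$ with $M=\left(\begin{smallmatrix}1&2n\\0&1\end{smallmatrix}\right)$.

**Words without inverses.** Take
$$Q_0=\sum x_i^2-\tfrac13\sum_{i<j}x_ix_j,\qquad v=(1,1,1),\qquad\varphi=x_1+x_2+x_3,$$
and call the resulting coefficient $\psi_0$. Here $r_i$ replaces $x_i$ by $-x_i+\frac13(x_j+x_k)$.

Apply a reduced word of length $L\ge1$ to $v$. By induction, the coordinate changed last has $3$-adic valuation $-L$, and the other two have larger valuation. All coordinates lie in $\mathbb Z[\frac13]$. So, for $l\ge1$, we have $9^l\psi_0(M)\in\mathbb Z$ exactly when $\gamma(M)$ has length at most $2l$.

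Suppose also that $\chi(M)=l$. In the infinite dihedral quotient of $\Delta$ obtained by setting $s_1=s_3$, the element $\gamma(M)$ maps to $(s_1s_2)^l$, which has length $2l$. So the reduced word of $\gamma(M)$ maps to this word letter by letter. Consequently, the conditions
$$2^l\,2^{-\chi(M)}=1,\qquad 9^l\psi_0(M)=k\in\mathbb Z,\qquad M_{11}>0$$
say exactly that $M$ is a product of $l$ factors $\mathsf A$ or $\mathsf B$.

**Bitwise conjunction.** For $0\le x<2^l$, let $x^*$ be the number obtained by reading the binary digits of $x$ in base $4$. By (7), $y=x^*$ holds exactly when some product $M$ of $l$ factors $\mathsf A,\mathsf B$ satisfies $\zeta_2(M)=x$ and $\zeta_4(M)=y$. This $M$ is unique.

For $x,y,z\in[0,2^l)$, the bitwise conjunction $z=x\wedge y$ holds exactly when
$$x^*+y^*=w^*+2z^*$$
for some $w\in[0,2^l)$. This $w$ is unique. Thus $\wedge$ on $l$-bit numbers is defined by a fixed system, in which $l$ is an unknown. Its auxiliary unknowns are uniquely determined and have size $2^{O(l)}$.

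**Computations.** Put $T=\lfloor n^{2/5}\rfloor$, defined by $T^5\le n^2<(T+1)^5$. As in the Cook–Levin theorem, for large $n$ the accepting paths correspond bijectively to the $T\times T$ arrays over a fixed alphabet with these properties:

- the first row is the initial configuration;
- the two outer columns consist of a boundary symbol;
- every $2\times3$ window belongs to a fixed list;
- no non-accepting state occurs in the last row.

Here halted configurations are repeated. We may assume that $n$ is written with its least significant digit first.

For each symbol $a$, let $X_a\in[0,2^{T^2})$ be the integer whose bit in position $iT+j$ records whether cell $(i,j)$ contains $a$. These integers describe an array exactly when
$$X_a\wedge X_{a'}=0\quad(a\ne a'),\qquad \sum_aX_a=2^{T^2}-1.$$

The first row has mask $2^T-1$, and the first column has mask $U=(2^{T^2}-1)/(2^T-1)$. Multiplying by powers of $2$ gives the masks of the last row and column. The initial configuration prescribes each $X_a\wedge(2^T-1)$ as a fixed integer combination of $1$, $n$, $2^{|n|}$ and $2^{T-1}$, where $|n|$ is the bit length of $n$.

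A forbidden window $(a_{ij})_{0\le i\le1,\,0\le j\le2}$ is excluded by the equation
$$(2^{T^2}-1-3U)\wedge\bigwedge_{i,j}2^{(1-i)T+2-j}X_{a_{ij}}=0 .$$

Taking $l=2T^2$, we obtain a single system with exactly $f(n)$ solutions for each large value of the unknown $n$. All its unknowns have size $2^{O(T^2)}=2^{o(n)}$.

**Conclusion.** Adjoin unknowns $m_1,m_2,m_3,k$ and the conditions
$$k\ge0,\qquad m_1=b^k,\qquad n=m_2k+m_3.$$
Also require every unknown to have absolute value at most $m_1$. Let $e$ be the integer that Proposition 4.1 attaches to this system.

Now prescribe $m_2=e$ and $m_3=r$, where $0\le r<e$. For large $k$ the size restrictions hold automatically, so there are exactly $f(ek+r)$ solutions with that value of $k$. The remaining values of $k$ contribute a rational number to the sum in Proposition 4.1. Hence
$$\sum_kf(ek+r)\,b^{-ek}\in\mathcal W.$$
Multiplying by $b^{-r}$ and summing over $r$ gives $\sum_n f(n)b^{-n}\in\mathcal W$. Proposition 2.2 completes the proof. ∎

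## 6. The digits of periods

A *circuit* is a straight-line program with the operations $+,-,\times$. Circuits over $\mathbb Z$ start from variables and the constant $1$. Circuits over $\mathbb Z[\frac12]$ may also use $\frac12$. Integer inputs to algorithms are written in binary.

Call $\alpha\in\mathbb R$ *accessible* if, for some $d$, a polynomial-time algorithm outputs on input $n$ a circuit for a polynomial $P_n\in\mathbb Z[\frac12][x_1,\dots,x_d]$ with
$$\Big|\alpha-\int_{[0,1]^d}P_n\Big|\le2^{-n}.$$
The accessible numbers form a ring $\mathcal C$; for products, use disjoint sets of variables. By expanding $P_n$, one can compute a fixed $\alpha\in\mathcal C$ to within $2^{-n}$ in time $2^{(\log n)^{O(1)}}$.

We use the following consequence of Ayoub's presentation of the ring of periods [Ay, §2.2]. For the equivalence of the usual definitions of periods, see [HM, Chapter 12].

> *Every period has the form $(2\pi i)^{-m}\int_{[0,1]^d}f$, where $f$ is holomorphic near the closed unit polydisc in $\mathbb C^d$ and algebraic over $\mathbb Q(z_1,\dots,z_d)$.*

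**Lemma 6.1.** *$\mathcal K$ is contained in the fraction field of $\mathcal C[i]$.*

*Proof.* Since $2\pi i=\int_0^112i\,(4-z^2)^{-1/2}dz$, it suffices to show that $\int_{[0,1]^d} f\in\mathcal C[i]$ for each $f$ as above.

We first apply the argument of Artin and Mazur. Let $V$ be the spectrum of the normalization of $\mathbb Q[z,f]$. Embed it in affine space using coordinates $z$ and $y=(y_1,\dots,y_r)$, with $y_1=f$. The $y_j$ are meromorphic and integral over holomorphic functions, so they are holomorphic. They define a holomorphic section $z\mapsto(z,y(z))$ of $V(\mathbb C)\to\mathbb C^d$.

By normality, the analytic local rings of $V$ are domains of dimension $d$. Along the section they surject onto the local rings of $\mathbb C^d$, so these surjections are isomorphisms. Hence, near each $z_0\in[0,1]^d$, there are equations $G=(G_1,\dots,G_r)$ in $\mathbb Z[z,y]$ such that $G(z,y(z))=0$ and $J=\partial G/\partial y$ is invertible along the section.

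Now consider the division-free Newton map
$$\Phi_z(y,W)=\big(y',\ 2W-WJ(z,y')W\big),\qquad y'=y-WG(z,y).$$
It fixes $w(z)=(y(z),J(z,y(z))^{-1})$, and its derivative there is zero. So there is $C\ge1$ such that
$$|\Phi_z(w)-w(z)|\le C|w-w(z)|^2$$
for $z$ near $z_0$ and $|w-w(z)|\le1$.

Choose $w_0$ with entries in $\mathbb Z[\frac12,i]$ and within $1/(2C)$ of $w(z)$ for all $z$ near $z_0$. The $j$-th iterate of $w_0$ is within $2^{-2^j}$ of $w(z)$. For real $z$, its real and imaginary parts are given by explicit circuits in $z$ of size $O(j)$. Divide $[0,1]^d$ into sufficiently small dyadic cubes, rescale each one, and add the results. ∎

The next lemma is a form of the known principle that coefficients of circuits can be computed by counting; compare [KS].

**Lemma 6.2.** *There is a polynomial-time rational-valued function $u$ with the following property. Given a circuit for $F=\sum c_jz^j\in\mathbb Z[z]$ and integers $k\ge0$ and $D\ge1$,*
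$$c_k/D\equiv\sum_yu(F,k,D,y)\pmod{\mathbb Z}.$$
*Here $y$ ranges over the binary strings of a length polynomial in the size of the input.*

*Proof.* We have $1/D\equiv\sum_{p^a\|D}t_p/p^a \pmod{\mathbb Z}$, where $t_p$ is the inverse of $D/p^a$ modulo $p^a$.

If the circuit has size $s$, then $\deg F\le2^s$. For each $p$, let $r$ be minimal with $L=p^r-1>\max(2^s,k)$. By Hensel's lemma, $z^L-1$ is the product over $\mathbb Z/p^a$ of its monic divisors $\phi$ that are irreducible modulo $p$. These are pairwise comaximal and have degree at most $r$.

On $(\mathbb Z/p^a)[z]/(z^L-1)$, the trace of $z^j$ is $L$ if $L\mid j$, and $0$ otherwise. Therefore
$$c_k\equiv L^{-1}\sum_\phi\operatorname{Tr}_{(\mathbb Z/p^a)[z]/(\phi)}\big(z^{L-k}F\big)\pmod{p^a}.$$

Let $y$ encode a triple $(p,a,\phi)$, with one string for each triple. Validity of the triple can be tested in polynomial time, by primality testing, irreducibility testing over $\mathbb F_p$, and repeated squaring. The trace can also be computed in polynomial time. For valid $y$, let $u$ be the residue of $t_pL^{-1}\operatorname{Tr}(z^{L-k}F)$ modulo $p^a$, divided by $p^a$. For other $y$, let $u=0$. ∎

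The following digit extraction formula is in the spirit of Bailey, Borwein and Plouffe [BBP]. For related results on algebraic numbers and integer circuits, see [DP, Me].

**Proposition 6.3.** *For each $\alpha\in\mathcal C$ there are a polynomial $q$ and a polynomial-time rational-valued function $u$ such that*
$$2^n\alpha\equiv\sum_{y\in\{0,1\}^{q(|n|)}}u(n,y)+O(2^{-n})\pmod{\mathbb Z}.$$

*Proof.* By tracking denominators gate by gate, we find in polynomial time an integer $e\ge0$ and a circuit for $P\in\mathbb Z[x]$ with $P_{2n}=2^{-e}P$. The main step is to replace $2^{-e}$ by the integral of a polynomial with integer coefficients.

Put $L=2n+e$, and
$$g(t)=\frac{1-(1-2t)^{2L}}2,\qquad w(t)=(2L+1)\binom{2L}Lt^L(1-t)^L,\qquad I=\int_0^1g^ew\,dt .$$
Both $g$ and $w$ lie in $\mathbb Z[t]$, and $\int_0^1w=1$. With $a=(1-2t)^2$, we have $0\le w\le(2L+1)(1-a)^L$ on $[0,1]$. Since $a(1-a)\le\frac14$,
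$$0\le1-2^eI\le e\int_0^1a^Lw\,dt\le e(2L+1)4^{-L}=O(2^{-2n}).$$
Hence $2^n\alpha=2^nI\int P+O(2^{-n})$. Moreover,
$$2^nI\int P=\sum_{k_0,\dots,k_d}\frac{c_k}{(k_0+1)\cdots(k_d+1)},$$
where $c_k$ is the coefficient of $t^{k_0}x_1^{k_1}\cdots x_d^{k_d}v^L$ in
$$2^n(2L+1)\,P(x)\,g(t)^e\,t^L(1-t)^L(1+v)^{2L}.$$

By repeated squaring, a circuit over $\mathbb Z$ for this polynomial can be constructed in time $|n|^{O(1)}$. In particular, the indices $k_i$ have $|n|^{O(1)}$ bits. Reduce to one variable by Kronecker substitution, and apply Lemma 6.2 to each summand. ∎

## 7. Proof of Theorem A

It suffices to construct a number $\beta=\sum f(n)2^{-n}$, with $f$ as in Theorem B, that is transcendental over $\mathcal K$. Indeed, $\beta$ is then a rational linear combination of elements of the set (a), and these cannot all be algebraic over $\mathcal K$. The same applies to (b) and (c).

**Construction.** Let $V_1,V_2,\dots$ be a standard enumeration of the nondeterministic one-tape machines with at most two choices per step, in which every machine occurs infinitely often. Put $n_0=1$ and $\beta_0=0$, and define
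$$n_j=2^{2^{n_{j-1}}},\qquad \beta_j=\beta_{j-1}+f(n_j)\,2^{-n_j}\qquad(j\ge1).$$
Here $f(n_j)$ is the number of paths of $V_j$, on input $(\beta_{j-1},n_j)$, that accept within $n_j^{1/10}$ steps. Put $f(n)=0$ for all other $n$, and let $\beta=\lim\beta_j$. Since $f(n)\le2^{n^{1/10}}$,
$$\beta-\beta_j=O(2^{-2n_j}). \tag{8}$$

The function $f$ satisfies the hypothesis of Theorem B. On input $n$, a machine first tests whether $n=n_j$ for some $j\ge1$. If so, it computes $\beta_{j-1}$ by exhaustive search, in time $2^{O(n_{j-1})}=(\log n)^{O(1)}$. It then simulates $V_j$, branching exactly when $V_j$ does. With quadratic overhead, this takes $n^{1/5}(\log n)^{O(1)}$ steps.

**Transcendence.** Suppose that $\beta$ is algebraic over $\mathcal K$. By Lemma 6.1, after clearing denominators and taking real or imaginary parts, $\beta$ is a root of a nonzero polynomial
$$P(X)=\sum_i a_iX^i\in\mathcal C[X].$$
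Take $P$ of minimal degree. Then $P'(\beta)\ne0$, and we may assume that $P'(\beta)>0$.

We now describe one machine $V$. Only its behavior on the inputs $(r,n)=(\beta_{j-1},n_j)$ with $j$ large matters, and all estimates refer to these inputs. Write $r=R/2^m$ with $m\le n_{j-1}$. Then $R$ and $2^m$ are $O(\log n)$, and $P'(r)\to P'(\beta)>0$.

Choose a polynomial $q=q(|n|)\ge|n|$ such that the formulas of Proposition 6.3 for all the $a_i$, each taken at any argument at most $n$, together have fewer than $2^q$ terms. Put $s=2q$. We have
$$2^{n-s}P(r)=\sum_iR^i\,2^{n-s-mi}a_i.$$
Apply Proposition 6.3 to each summand, multiply the terms by $-R^i$, take fractional parts, and append the term $\frac12$. This gives at most $2^q$ rational numbers $u_y\in[0,1)$, each computable in time $(\log n)^{O(1)}$, such that
$$\sum_yu_y\equiv\tfrac12-2^{n-s}P(r)+o(1)\pmod{\mathbb Z}. \tag{9}$$

The machine $V$ first computes a rational number $\rho=P'(r)+O(2^{-s})$. This takes time $2^{(\log s)^{O(1)}}=n^{o(1)}$. It then guesses $y$ and creates exactly $\lfloor2^su_y/\rho\rfloor$ accepting paths. Its running time is $n^{o(1)}$. Its total number $F$ of accepting paths satisfies
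$$F=O(2^{3q}),\qquad P'(r)\,2^{-s}F=\sum_yu_y+O(2^{q-s}). \tag{10}$$

Take a large $j$ with $V_j=V$. The time limit $n^{1/10}$ is not reached, so $f(n)=F$. By (8), $\beta=r+F2^{-n}+O(2^{-2n})$. Taylor's formula, together with (9) and (10), now gives
$$0=2^{n-s}P(\beta)=2^{n-s}P(r)+P'(r)\,2^{-s}F+O(2^{6q-n})\equiv\tfrac12+o(1)\pmod{\mathbb Z}.$$
This is impossible for large $j$. Hence $\beta$ is transcendental over $\mathcal K$, and Theorem A follows. ∎

## References

[Am] J. O. Amao, *On a certain Hilbert polynomial*, J. London Math. Soc. 14 (1976).

[Ay] J. Ayoub, *Periods and the conjectures of Grothendieck and Kontsevich–Zagier*, Eur. Math. Soc. Newsl. 91 (2014).

[BBP] D. Bailey, P. Borwein, S. Plouffe, *On the rapid computation of various polylogarithmic constants*, Math. Comp. 66 (1997).

[BGJKM] J. I. Burgos Gil, W. Gubler, P. Jell, K. Künnemann, F. Martin, *Differentiability of non-Archimedean volumes and non-Archimedean Monge–Ampère equations*, Algebr. Geom. 7 (2020).

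[BN] C. Bornträger, M. Nickel, *Algebraic volumes of divisors*, Eur. J. Math. 5 (2019); arXiv:1611.10116.

[CHST] S. D. Cutkosky, H. T. Hà, H. Srinivasan, E. Theodorescu, *Asymptotic behavior of the length of local cohomology*, Canad. J. Math. 57 (2005).

[CO] S. Cantat, K. Oguiso, *Birational automorphism groups and the movable cone theorem for Calabi–Yau manifolds of Wehler type via universal Coxeter groups*, Amer. J. Math. 137 (2015); arXiv:1107.5862.

[Cu] S. D. Cutkosky, *Zariski decomposition of divisors on algebraic varieties*, Duke Math. J. 53 (1986).

[DLP] S. Das, S. Landsittel, V. A. Pham, *Transcendental epsilon multiplicity via divisor volumes*, arXiv preprint, June 2026.

[DP] S. Datta, R. Pratap, *Computing bits of algebraic numbers*, arXiv:1112.4295.

[Gr] Ł. Grabowski, *On Turing dynamical systems and the Atiyah problem*, Invent. Math. 198 (2014).

[HM] A. Huber, S. Müller-Stach, *Periods and Nori Motives*, Springer, 2017.

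[JM] J. P. Jones, Yu. V. Matiyasevich, *Register machine proof of the theorem on exponential Diophantine representation of enumerable sets*, J. Symbolic Logic 49 (1984).

[KLM] A. Küronya, V. Lozovanu, C. Maclean, *Volume functions of linear series*, Math. Ann. 356 (2013); arXiv:1008.3986.

[KS] N. Kayal, C. Saha, *On the sum of square roots of polynomials and related problems*, ACM Trans. Comput. Theory 4 (2012).

[KZ] M. Kontsevich, D. Zagier, *Periods*, in *Mathematics Unlimited: 2001 and Beyond*, Springer, 2001.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Le] J. Lesieutre, *A projective variety with discrete, non-finitely generated automorphism group*, Invent. Math. 212 (2018).

[Me] A. Meiburg, *$\exists\mathbb R\subseteq\mathsf{CH}$*, arXiv:2610.10514.

[Yo] M. Yoshinaga, *Periods and elementary real numbers*, arXiv:0805.0349.
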